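\documentclass{amsart}

\usepackage{amsthm,amssymb,amsfonts}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\Jell}{J_{\mathrm{ell}}}
\newcommand{\Jred}{J_{\mathrm{red}}}
\newcommand{\Jone}{J_{\mathrm{one}}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\ep}{\varepsilon}
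\newcommand{\ph}{\varphi}
\DeclareMathOperator*{\Res}{Res}

\numberwithin{equation}{section}

\begin{document}

\title[Poisson summation in the trace formula for $\GL_n$]{Poisson summation in the trace formula for $\GL_n$ and the cokernel of a random matrix pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic part of the trace formula for $\GL_n$ is a sum over irreducible polynomials of degree $n$. As a first step in Beyond Endoscopy, Frenkel, Langlands, and Ng\^o proposed to apply Poisson summation to the coefficients of these polynomials and to recover the trivial representation from the zero frequency. This was done for $n=2$ by Altu\u{g} and for $n=3$ by Deng and Espinosa. We do it for every $n$, every number field, and every test function. The zero frequency is the total contribution of the one-dimensional representations, plus an explicit integral that obeys the Ramanujan bound up to $\ep$. For Hecke operators over $\bQ$, we also show that the rest of the formula is smaller than the trivial representation by a power. Our proof trades a thin family of matrices for a Haar-random one, a step resembling one of Cheong, Liang, and Strand for cokernels, and then computes the distribution of the size of the cokernel of a random pencil.
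\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ring of adeles $\bA$, and let $G=\GL_n$ with $n\geq 2$. Fix a Haar measure on $G(\bA)$. Let $G(\bA)^1$ be the kernel of $y=|\det g|$, with the measure for which the quotient measure is $dy/y$. A \textbf{test function} is an element $\ph\in C_c^\infty(G(\bA)^1)$, extended to $G(\bA)$ so that it is invariant under positive real scalars. For a monic irreducible $f\in F[x]$ of degree $n$, put
\[J_f(\ph):=\int_{G(\bA)^1/G(F)}\ \sum_{\substack{\gamma\in G(F):\\ \det(xI_n-\gamma)=f}}\ph(g\gamma g^{-1})\,dg.\]
This is a volume times an orbital integral, and $\Jell(\ph):=\sum_fJ_f(\ph)$ is the regular elliptic part of the trace formula. On the spectral side, the one-dimensional representations contribute
\[\Jone(\ph):=\sum_{\chi}\int_{G(\bA)^1}\ph(g)\chi(\det g)\,dg,\]
where $\chi$ runs over the characters of the norm one idele class group $\bA^1/F^\times$. For the $N$-th Hecke operator over $\bQ$ this has size about $N^{n-1}$, while a cusp form is expected to contribute about $N^{(n-1)/2}$. Langlands' program of Beyond Endoscopy \cite{Lan} averages the trace formula over Hecke operators, so it requires that $\Jone$ first be found on the geometric side and removed.

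Write the polynomials as
\[f_{a,b}(x):=x^n+a_1x^{n-1}+\cdots+a_{n-1}x+(-1)^nb,\qquad a=(a_1,\dots,a_{n-1}).\]
Frenkel, Langlands, and Ng\^o \cite{FLN} proposed to find $\Jone$ by Poisson summation in $a$. Altu\u{g} \cite{Alt1} achieved this for $\GL_2$ over $\bQ$, and Arthur \cite{Art1,Art2} asked for the extension to higher rank.

\begin{prob}\label{prob}
Extend $a\mapsto J_{f_{a,b}}(\ph)$, by a formula built from local data, to a function of all $a$ for which Poisson summation is valid. Then extract $\Jone(\ph)$ from the zero frequency.
\end{prob}

Our main result solves this problem for all $n$, $F$, and $\ph$. (See Theorem \ref{main}.) Its arithmetic input has an elementary form over $\bQ$, which we state first. For a monic $f\in\bZ[x]$, let $\rho_f(m)$ be the number of ideals of index $m$ in $\bZ[x]/(f)$. It depends only on $f$ modulo $m$, so for $b\in\bZ$ and $\xi\in\bZ^{n-1}$ we may define
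\[\Kl(\xi,b;m):=\frac{1}{m^{n-1}}\sum_{a\in(\bZ/m\bZ)^{n-1}}\rho_{f_{a,b}}(m)\,e^{-2\pi i\,a\cdot\xi/m}.\]

\begin{thm}\label{mean}
For any nonzero integer $b$ and $\re(s)>1$, we have
\[\sum_{m=1}^\infty\frac{\Kl(0,b;m)}{m^s}=\frac{\zeta(s)\zeta(2s)\cdots\zeta(ns)}{\zeta(s+1)\zeta(2s+1)\cdots\zeta((n-1)s+1)}\sum_{d_1\cdots d_n=|b|}\ \prod_{i=1}^nd_i^{-(i-1)s}.\]
\end{thm}

\begin{rmk}
For $n=2$, the right-hand side divided by $\zeta(s)$ is, up to normalization, the Dirichlet series computed in \cite{Alt1}.
\end{rmk}

We now define the extension. Let $C_f$ be the matrix of multiplication by $x$ modulo $f$ in the basis $1,x,\dots,x^{n-1}$, and let $e_1,\dots,e_n$ be the standard column vectors. For $a\in\bA^{n-1}$, $b\in F^\times$, $f=f_{a,b}$, and a Schwartz--Bruhat function $\Phi$ on $\bA^n$, put
\begin{equation}\label{z}
z(s,f;\ph,\Phi):=\int_{G(\bA)}\ph(gC_fg^{-1})\,\Phi(ge_1)\,|\det g|^s\,dg.
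\end{equation}
This converges absolutely for $\re(s)>1$ by Lemma \ref{bound}. Fourier transforms are taken with respect to a fixed nontrivial character $\psi$ of $\bA/F$ and self-dual measures. We choose once and for all
\begin{itemize}
\item a function $\Phi=\Phi_\infty\otimes\mathbf{1}_{\widehat{\cO}_F^n}$ with $\Phi(0)=0$ and $\widehat{\Phi}(0)=1$, and
\item a function $w\in C_c^\infty(\bR_{>0})$ whose Mellin transform $W(s):=\int_0^\infty w(y)y^{-s}\,dy/y$ satisfies $W(1)=1$ and $W(1/j)=W(1-1/j)=0$ for $2\leq j\leq n$.
\end{itemize}
Such a $w$ exists because applying $y\,d/dy$ multiplies $W(s)$ by $s$. With $\ph^{T}(g):=\ph(g^{T})$, define
\begin{equation}\label{Theta}
\Theta(a,b):=\frac{1}{2\pi i}\int_{\re(s)=2}\Big(W(s)\,z(s,f_{a,b};\ph,\Phi)-W(1-s)\,z(s,f_{a,b};\ph^T,\widehat{\Phi})\Big)\,ds.
\end{equation}
Let $\widehat{\Theta}(\xi,b)$ be its Fourier transform in $a\in\bA^{n-1}$.

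Throughout, $S$ is a finite set of places containing the archimedean ones and those where $\psi$ is ramified. For a finite place $v$ with residue field of size $q_v$, let $\omega_s$ be the zonal spherical function on $G(F_v)$ with Satake parameter
\[\big(q_v^{s(n-1)/2},\,q_v^{s(n-3)/2},\,\dots,\,q_v^{-s(n-1)/2}\big).\]
We use the same symbol for the product over $v\notin S$. Thus $\omega_1=1$ belongs to the trivial representation, and $\omega_0$ is Harish-Chandra's function $\Xi$, which bounds every tempered spherical function.

\begin{thm}[Main theorem]\label{main}
Let $\ph$ be any test function.
\begin{enumerate}
\item If $a\in F^{n-1}$ and $f_{a,b}$ is irreducible, then $\Theta(a,b)=J_{f_{a,b}}(\ph)$.
\item For each $b\in F^\times$, the function $\Theta(\cdot,b)$ is continuous and compactly supported on $\bA^{n-1}$, and it is zero for all but finitely many $b$. We have
\[\sum_{a\in F^{n-1}}\Theta(a,b)=\sum_{\xi\in F^{n-1}}\widehat{\Theta}(\xi,b),\]
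and the right-hand side converges absolutely.
\item We have
\[\sum_{b\in F^\times}\widehat{\Theta}(0,b)=\Jone(\ph)+R(\ph),\]
where $R(\ph)$ is the contour integral \eqref{R}. If $\ph=\ph_S\otimes h$ with $h$ in the spherical Hecke algebra of $G(\bA^S)$, then for $0<\ep<1/n$ there is a constant $C$, independent of $h$, such that
\[|R(\ph)|\leq C\int_{G(\bA^S)}|h(g)|\,\omega_\ep(g)\,dg.\]
\end{enumerate}
Consequently, if $\Jred(\ph)$ denotes the finite sum of $\Theta(a,b)$ over the reducible $f_{a,b}\in F[x]$ with $b\neq0$, then
\begin{equation}\label{formula}
\Jell(\ph)-\Jone(\ph)=R(\ph)-\Jred(\ph)+\sum_{b\in F^\times}\ \sum_{\xi\in F^{n-1}\smallsetminus\{0\}}\widehat{\Theta}(\xi,b).
\end{equation}
\end{thm}

\begin{rmk}
Only finitely many $J_f(\ph)$ are nonzero, so the mere existence of an interpolating function says nothing. The content of Theorem \ref{main} is that the specific function \eqref{Theta} works. It is built from Euler products whose factors at $s=1$ are, up to constants, the local densities of characteristic polynomials considered in \cite{FLN}. (See Lemma \ref{change}.) The term $\Jred$ completes the sum over $a$ to a full lattice, as the terms with square discriminant do in \cite{Alt1}.
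\end{rmk}

\subsection{Status of Problem \ref{prob}}
Frenkel, Langlands, and Ng\^o observed that each local density integrates to the local trace of the trivial representation. However, the densities are singular along the discriminant and their product does not converge absolutely, so Poisson summation does not apply directly. For unramified Hecke operators on $\GL_2$ over $\bQ$, Altu\u{g} \cite{Alt1} removed both difficulties with an approximate functional equation, and \eqref{Theta} is a version of his device. His theorem was extended to totally real fields by Emory, Espinosa-Lara, Kundu, and Wong \cite{EEKW} and to ramified test functions by Cheng \cite{Che}. Deng and Espinosa \cite{DE1} treated $\GL_3$ over $\bQ$ by means of an $L$-function of cubic orders, whose functional equation is the subject of \cite{YLee} and \cite{DE2}. We know of no earlier result for any $n\geq4$.

These works rest on explicit formulas for $p$-adic orbital integrals in small rank. They also work with $\zeta_E(s)/\zeta_F(s)$ for extensions $E/F$ of degree $n$, and for $n\geq5$ this quotient is not known to be entire. We need no formula for an individual orbital integral, and we never divide by $\zeta_F(s)$.

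When $n$ is prime, the one-dimensional representations make up the whole noncuspidal discrete spectrum \cite{MW}, so \eqref{formula} removes all of it. For composite $n$ there are further residual representations, and Arthur \cite{Art2} has suggested where to look for them among the nonzero frequencies. We do not address that question.

\subsection{Hecke operators over $\bQ$}
Let $F=\bQ$, and give $\GL_n(\widehat{\bZ})$ volume $1$. Fix $\ph_\infty\in C_c^\infty(G(\bR)/\bR_{>0})$, and let $\ph_N$ be its product with the indicator function of $\{X\in\M_n(\widehat{\bZ}):\det X\in N\widehat{\bZ}^\times\}$. Then
\[\Jone(\ph_N)=\deg(T_N)\int_{G(\bR)^1}\ph_\infty(g)\,dg,\qquad N^{n-1}\leq\deg(T_N)\ll N^{n-1+\ep},\]
where $\deg(T_N)$ is the number of subgroups of index $N$ in $\bZ^n$. Only $b=\pm N$ occurs. The proof of Theorem \ref{main} gives $\Theta(a,b)=\sum_m\rho_{f_{a,b}}(m)B_m(a,b)$ for $a\in\bZ^{n-1}$, with $B_m(\cdot,b)\in C_c^\infty(\bR^{n-1})$ rapidly decreasing in $m$. Hence the last term of \eqref{formula} is
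\[\Sigma(N):=\sum_{b=\pm N}\ \sum_{m=1}^\infty\ \sum_{\xi\in\bZ^{n-1}\smallsetminus\{0\}}\Kl(\xi,b;m)\int_{\bR^{n-1}}B_m(a,b)\,e^{2\pi i\,a\cdot\xi/m}\,da.\]
The next theorem shows that no part of the main term remains on the right-hand side of \eqref{formula}.

\begin{thm}\label{saving}
There is $\delta=\delta(n)>0$ such that for every $\ep>0$ we have
\[R(\ph_N)\ll N^{\frac{n-1}{2}+\ep},\qquad \Jred(\ph_N)\ll N^{n-1-\frac{n-1}{n}+\ep},\qquad \Sigma(N)\ll N^{n-1-\delta},\]
with constants independent of $N$.
\end{thm}

\begin{rmk}
For $n=2$, Altu\u{g} \cite{Alt2} obtained an explicit saving by estimating the nonzero frequencies directly. Our bound for $\Sigma(N)$ is indirect. It uses the equidistribution of Hecke points \cite{COU}, so it gives no new bound for Hecke eigenvalues.
\end{rmk}

\subsection{Relation to cokernels of random matrices}
Cheong, Liang, and Strand \cite{CLS} study the cokernel of $P(X)$ for a random matrix $X$ over $\bZ/p^k\bZ$. Following Lee \cite{JLee}, they replace $P(X)$ by the pencil $X-tI_n$. Pencils form a thin family of matrices over $(\bZ/p^k\bZ)[t]/(P)$, and their key step is to show that this family can be traded for a uniformly random matrix, for which the count can be done block by block. (See also \cite{CH}.)

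One step of our proof resembles theirs. The zero frequency is an average over the thin family of companion matrices, and we trade it for an average over all pairs $(X,u)$ of a matrix and a vector. The quantity to be averaged becomes a power of the absolute value of
\[\Delta(X,u):=\det(u,Xu,\dots,X^{n-1}u).\]
Over $\bZ_p$, the number $|\Delta(X,u)|^{-1}$ is the size of the cokernel of the $n\times(n+1)$ pencil $(xI_n-X,\,u)$ over $\bZ_p[x]$. The larger family is invariant under multiplication on both sides, and this determines the distribution of that size exactly, even when $\det X$ and the cokernel of $X$ are prescribed. (See Lemma \ref{final}.)

Several ingredients come from earlier work. For irreducible $f\in F[x]$, the integral \eqref{z} is the elliptic term in the trace formula of Jacquet and Zagier \cite{JZ}, studied for $\GL_n$ by Flicker \cite{Fli}. Its unramified factors are Yun's zeta functions of orders \cite{Yun}, whose relevance to Problem \ref{prob} was pointed out by Arthur. The proof of Lemma \ref{final} is modeled on the reduction of a Haar unitary matrix to Hessenberg form, as in \cite{KN}. The control of the cusp in Section \ref{hecke} by a zeta function follows an idea used in \cite{ELMV}.

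\section{From polynomials to random matrices}\label{local}

In this section, we set up the local integrals, state the lemma on which everything else rests, and deduce Theorem \ref{mean} from it.

\subsection{A change of variables}
Let $v$ be a place, with normalized absolute value and self-dual measure on $F_v$. Put $\lambda_v:=(1-q_v^{-1})^{-1}$ if $v$ is finite and $\lambda_v:=1$ otherwise. All terms of Theorem \ref{main} scale in the same way with the Haar measure, so we may take
\[dg=\lambda_v|\det g|^{-n}\,d^+g,\qquad d^\times b=\lambda_v|b|^{-1}\,db,\]
where $d^+g$ is the additive measure on $\M_n(F_v)$. On $G_b:=\{X:\det X=b\}$, define $d_bX$ by $dg=d_bX\,d^\times b$. Equivalently, $d^+X=|b|^{n-1}\,d_bX\,db$. The measures $d_bX$ are the translates of one Haar measure on $\SL_n(F_v)$.

\begin{lem}\label{change}
The map $(g,f)\mapsto(X,u)=(gC_fg^{-1},ge_1)$ is an isomorphism of schemes over $\bZ$ from $G\times\{\text{monic }f\text{ of degree }n\}$ onto the open set where $\Delta(X,u)$ is invertible. We have $\det g=\Delta(X,u)$, and for fixed $b\in F_v^\times$,
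\[|\det g|\,dg\,da=\lambda_v|b|^{n-1}\,d_bX\,du.\]
\end{lem}

\begin{proof}
Since $C_f^{j}e_1=e_{j+1}$ for $j<n$, the inverse is given by $g=(u,Xu,\dots,X^{n-1}u)$ and $f=\det(xI_n-X)$. The Jacobian determinant is a unit in the coordinate ring over $\bZ$, so it equals $\pm(\det g)^k$ for some $k$. Scaling $g$ fixes $X$ and scales $u$, which forces $nk+n^2=n$. Thus $d^+X\,du=|\det g|^{1-n}\,d^+g\,da\,db$. The map preserves $b$, so we may divide the underlying differential forms by $db$.
\end{proof}

Let $z_v$ be the local analogue of \eqref{z}. The set $\Delta=0$ has measure zero in $G_b(F_v)\times F_v^n$, so Lemma \ref{change} gives
\begin{equation}\label{avg}
\int_{F_v^{n-1}}z_v(s,f_{a,b};\ph_v,\Phi_v)\,da=\lambda_v|b|^{n-1}\int_{G_b(F_v)}\int_{F_v^n}\ph_v(X)\Phi_v(u)|\Delta(X,u)|^{s-1}\,du\,d_bX
\end{equation}
whenever either side converges absolutely.

Let $K_v$ be the standard maximal compact subgroup of $G(F_v)$. On $F_v^n$ and its exterior powers, let $\|\cdot\|$ be the maximum norm, the Euclidean norm, or the square of the Hermitian norm, according as $v$ is finite, real, or complex. Put
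\begin{equation}\label{omega}
\omega_s(X):=\int_{K_v}\Bigg(|\det X|^{-\frac{n-1}{2}}\prod_{j=1}^{n-1}\|Xke_1\wedge\cdots\wedge Xke_j\|\Bigg)^{s-1}dk,\qquad D(X,u):=\frac{|\Delta(X,u)|}{|\det X|^{\frac{n-1}{2}}},
\end{equation}
where $dk$ has mass $1$. For finite $v$, the first expression is the usual integral formula for the spherical function in the introduction. Both expressions are unchanged when $X$ is multiplied by a scalar.

\begin{lem}\label{final}
Fix $X\in G(F_v)$. Let $(k_1,k_2)$ be Haar-random in $\{(k_1,k_2)\in K_v^2:\det k_1=\det k_2\}$, and put $Y:=k_1Xk_2^{-1}$. For real $s$ and any measurable $K_v$-invariant function $\Phi_v\geq0$, we have
\[\int_{F_v^n}\Phi_v(u)\,\bE\big[D(Y,u)^{s-1}\big]\,du=\omega_s(X)\int_{F_v^n}\Phi_v(u)\prod_{j=1}^n\|(u_1,\dots,u_j)\|^{s-1}\,du.\]
The same holds for complex $s$ if the two sides are finite at $\re(s)$. If $v$ is finite, $\vol(\cO_v)=1$, $\Phi_v=\mathbf{1}_{\cO_v^n}$, and $\re(s)>0$, then the last integral equals $\lambda_v^{-1}L_v(s)$, where
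\[L_v(s):=\frac{\prod_{j=1}^{n-1}(1-q_v^{-1-js})}{\prod_{j=1}^{n}(1-q_v^{-js})}.\]
\end{lem}

We prove this in Section \ref{prooffinal}.

\subsection{Lemma \ref{final} implies Theorem \ref{mean}}
Let $v$ be finite. For a monic $f\in\cO_v[x]$ of degree $n$, put $A_f:=\cO_v[x]/(f)$ and $\zeta_{f,v}(s):=\sum_I[A_f:I]^{-s}$, summed over the ideals of finite index. Then
\begin{equation}\label{ideals}
z_v(s,f;\mathbf{1}_{\M_n(\cO_v)},\mathbf{1}_{\cO_v^n})=\vol(K_v)\,\zeta_{f,v}(s).
\end{equation}
Indeed, the integrand is nonzero exactly when $L=g^{-1}\cO_v^n$ is an $A_f$-module containing $A_f=\cO_v^n$, and then $|\det g|=[L:A_f]^{-1}$. The coefficient of $x^{n-1}$ in a product defines a perfect pairing on $A_f$, and taking the dual lattice matches these $L$ with the ideals of the same index. If $f$ is not integral, the left-hand side of \eqref{ideals} is zero.

\begin{proof}[Proof that Lemma \ref{final} implies Theorem \ref{mean}]
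By the Chinese Remainder Theorem, the series is the product over all primes $p$ of $\int_{\bZ_p^{n-1}}\zeta_{f_{a,b},p}(s)\,da$. Let $r$ be the $p$-adic valuation of $b$. The set $G_b\cap\M_n(\bZ_p)$ is stable under $X\mapsto k_1Xk_2^{-1}$ when $\det k_1=\det k_2$. In particular it is stable under conjugation by $K_p$, which lets us drop the average over $k$ in \eqref{omega}. By \eqref{ideals}, \eqref{avg}, and Lemma \ref{final}, the factor at $p$ is therefore
\[\frac{L_p(s)\,p^{-(n-1)r}}{\vol(K_p)}\int_{G_b\cap\M_n(\bZ_p)}\ \prod_{j=1}^{n-1}\|Xe_1\wedge\cdots\wedge Xe_j\|^{s-1}\,d_bX.\]
The integrand is constant on the cosets $\SL_n(\bZ_p)X$, each of which has measure $\vol(K_p)$. By the Hermite normal form, there are $p^{\sum_i(i-1)r_i}$ cosets with an upper triangular representative whose diagonal has valuations $r_1,\dots,r_n$. On these the integrand is $p^{-(s-1)\sum_i(n-i)r_i}$. Thus the factor at $p$ equals
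\begin{equation}\label{hermite}
L_p(s)\sum_{r_1+\cdots+r_n=r}p^{-s\sum_i(n-i)r_i},
\end{equation}
and the product of these factors is the stated expression.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Strategy for proof of Theorem \ref{main}}
Poisson summation on $F^n$ writes the constant function $1$ on $G(\bA)/G(F)$ as a sum over nonzero vectors and covectors. Inserting this into $J_f$ gives part (1). The weight $w$ keeps $\det g=\Delta(X,u)$ away from zero. As a result, $\Theta$ is a rapidly convergent sum of Schwartz--Bruhat functions, which gives part (2). For part (3), Lemma \ref{final} evaluates the integral of \eqref{z} over $a$ and continues it to $\re(s)>0$. The pole at $s=1$ gives $\Jone$, and the zeros of $W$ cancel the poles at $s=1/2,\dots,1/n$.

\subsection{Useful lemmas}
We use the following theorem of Harish-Chandra \cite[Section 17]{HC}. If $v$ is archimedean and $\ph_v\in C_c^\infty(G(F_v))$, then the orbital integrals of $\ph_v$, multiplied by the square root of the absolute value of the Weyl discriminant, are bounded on the regular part of each maximal torus. By the Weyl integration formula, the image of $\ph_v(X)\,d^+X$ under $X\mapsto\det(xI_n-X)$ then has an essentially bounded density.

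\begin{lem}\label{bound}
Let $\sigma>1$.
\begin{enumerate}
\item For finite $v$ and monic $f\in\cO_v[x]$ of degree $n$, we have $\zeta_{f,v}(\sigma)\leq1+Cq_v^{-\sigma}$ with $C=C(n,\sigma)$.
\item Let $\Omega\subset G(F_v)$ be compact. Let $\Phi_v$ be the indicator function of a compact set if $v$ is finite, and $(1+\|u\|)^{-k}$ with $k>n\sigma$ if $v$ is archimedean. Then $z_v(\sigma,f;\mathbf{1}_\Omega,\Phi_v)$ is bounded in $f$.
\end{enumerate}
In particular, for fixed $b$, the integral $z(\sigma,f_{a,b};|\ph|,|\Phi|)$ is bounded in $a\in\bA^{n-1}$.
\end{lem}

\begin{proof}
(1) Write $A=A_f$ and $q=q_v$, and let $\varpi$ be a uniformizer. For an ideal $I$ of finite index, let $g_j$ be the monic divisor of $f$ modulo $\varpi$ that generates the image of $(I:\varpi^j)$ in $A/\varpi A$. Then $g_{j+1}$ divides $g_j$, and $[A:I]=\prod_{j\geq0}q^{\deg g_j}$.

Suppose that $I'=(I:\varpi)$ and the image $\bar{I}\subset A/\varpi A$ are given. Then $I/\varpi I'$ is a submodule of $A/\varpi I'$ that maps isomorphically onto $\bar I$. Two such submodules differ by a homomorphism $\bar I\to\varpi A/\varpi I'\simeq A/I'$. Since $\bar I$ is cyclic and killed by $\varpi$, the number of these is at most the size of the $\varpi$-torsion of $A/I'$, which is $q^{\deg g_1}$. By induction, at most $\prod_{j\geq1}q^{\deg g_j}$ ideals share a given sequence $(g_j)$.

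There are at most $(l+2)^n$ sequences whose last nonconstant member is $g_l$. Each contributes at most $q^{-\sigma}2^{(1-\sigma)l}$ to $\zeta_{f,v}(\sigma)$. Summing over $l\geq0$ proves (1).

(2) For finite $v$, rescaling $X$ and $u$ by a power of $\varpi$ reduces the claim to (1) and \eqref{ideals}. Let $v$ be archimedean. On the support of the integrand we have $|\det g|=|\Delta(X,u)|\ll\|u\|^n$. So it suffices to bound $z_v(1,f;\ph_v,\Phi')$, where $\ph_v\geq0$ is smooth with compact support and $\Phi'\geq0$ is continuous and integrable. By Lemma \ref{change}, this function of $f$ is $\int\Phi'$ times the density described above, so it is bounded almost everywhere. It is lower semicontinuous by Fatou's lemma, so it is bounded everywhere.

The last assertion follows by using (2) at finitely many places and (1) at the others.
\end{proof}

Every test function has the form $\ph_S\otimes h$ with $h$ spherical, once $S$ is large enough. Let $\kappa:=\vol(\bA^1/F^\times)$ and $\lambda_S:=\prod_{v\in S}\lambda_v$. By Tate's thesis, $\kappa=\lambda_S\Res_{s=1}\zeta_F^S(s)$. Put
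\[L^S(s):=\prod_{v\notin S}L_v(s)=\frac{\prod_{j=1}^n\zeta_F^S(js)}{\prod_{j=1}^{n-1}\zeta_F^S(js+1)},\qquad Z(s,b;\ph,\Psi):=\int_{\bA^{n-1}}z(s,f_{a,b};\ph,\Psi)\,da.\]

\begin{lem}\label{cont}
Let $\ph=\ph_S\otimes h$, let $\Psi=\Psi_S\otimes\bigotimes_{v\notin S}\mathbf{1}_{\cO_v^n}$ be a Schwartz--Bruhat function, and let $b\in F^\times$. For $\re(s)>1$, we have
\[Z(s,b;\ph,\Psi)=\lambda_S\,L^S(s)\,I_S(s,b)\,I^S(s,b),\]
where
\[I_S(s,b):=\int_{G_b(F_S)}\int_{F_S^n}\ph_S(X)\Psi_S(u)D(X,u)^{s-1}\,du\,d_bX,\qquad I^S(s,b):=\int_{G_b(\bA^S)}h(X)\,\omega_s(X)\,d_bX.\]
The function $I^S$ is entire and bounded in vertical strips. The function $I_S$ is holomorphic for $\re(s)>0$ and bounded on $\ep\leq\re(s)\leq2$, uniformly in $b$. Moreover,
\begin{equation}\label{res}
\Res_{s=1}Z(s,b;\ph,\Psi)=\kappa\,\widehat{\Psi}(0)\int_{G_b(\bA)}\ph(X)\,d_bX.
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{avg} at every place. The product formula for $b$ removes the factors $|b|_v^{n-1}$ and lets us replace $|\Delta|$ by $D$ everywhere. For $v\notin S$, both $h$ and $d_bX$ are invariant under $X\mapsto k_1Xk_2^{-1}$ with $\det k_1=\det k_2$, so Lemma \ref{final} evaluates the integral over $u$. This gives the factorization. The integral $I^S$ is over a compact set, so it has the stated properties.

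For $I_S$, bound $|\ph_S|$ by a continuous function $\ph'$ that is bi-invariant under $\prod_{v\in S}K_v$, invariant under $\bR_{>0}$, and compactly supported modulo $\bR_{>0}$. Bound $|\Psi_S|$ by a multiple of a product of $K_v$-invariant functions $\Phi_v$ of the kind in Lemma \ref{bound}(2), with $k$ large. Now apply Lemma \ref{final} at each $v\in S$ with $\sigma=\re(s)$. Its last integral is clearly finite for $\sigma\geq1$. For $0<\sigma\leq1$ it is at most $\int\Phi_v(u)\prod_j|u_j|^{\sigma-1}\,du<\infty$. Hence $I_S$ converges absolutely and locally uniformly for $\re(s)>0$, and on the given strip
\[|I_S(s,b)|\ll\int_{G_b(F_S)}\ph'(X)\,\omega_\sigma(X)\,d_bX.\]
As a function of $b\in F_S^\times$, the right-hand side is continuous, invariant under $\bR_{>0}$, and compactly supported modulo $\bR_{>0}$. So it is bounded.

At $s=1$, all factors of $L^S(s)$ other than $\zeta_F^S(s)$ cancel, and $\omega_1=1$. This gives \eqref{res}.
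\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof that Lemma \ref{final} implies Theorem \ref{main}]
The function $w^\vee(y):=y\,w(1/y)$ has Mellin transform $W(1-s)$. By Mellin inversion and Lemma \ref{bound}, we have $\Theta=\Theta_1-\Theta_2$, where, for $f=f_{a,b}$,
\begin{align*}
\Theta_1(a,b)&=\int_{G(\bA)}\ph(gC_fg^{-1})\,\Phi(ge_1)\,w(|\det g|)\,dg,\\
\Theta_2(a,b)&=\int_{G(\bA)}\ph^T(gC_fg^{-1})\,\widehat{\Phi}(ge_1)\,w^\vee(|\det g|)\,dg.
\end{align*}

\textbf{Step 1}. We prove (1). Let $g\in G(\bA)$, and put $y=|\det g|$ and $g^*=(g^T)^{-1}$. Poisson summation gives $y\sum_{u\in F^n}\Phi(gu)=\sum_{u\in F^n}\widehat{\Phi}(g^*u)$. Since $\Phi(0)=0$ and $\widehat\Phi(0)=1$, we get
\[\frac{w(y)}{y}=w(|\det g|)\sum_{u\neq0}\Phi(gu)-w^\vee(|\det g^*|)\sum_{u\neq0}\widehat{\Phi}(g^*u).\]
Multiply by $\sum_\gamma\ph(g\gamma g^{-1})$, summed over the $\gamma\in G(F)$ with characteristic polynomial $f$, and integrate over $G(\bA)/G(F)$. The left-hand side gives $W(1)J_f(\ph)=J_f(\ph)$.

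As $f$ is irreducible, $\Delta(\gamma,u)\neq0$ for all $u\neq0$. By Lemma \ref{change}, the pairs $(\gamma,u)$ form a single free $G(F)$-orbit, that of $(C_f,e_1)$. So the first term on the right unfolds to $\Theta_1(a,b)$. After the substitutions $g\mapsto g^*$ and $\gamma\mapsto\gamma^T$, the second unfolds to $\Theta_2(a,b)$. Both converge absolutely by Lemma \ref{bound}.

\

\textbf{Step 2}. We prove (2). If $\Theta(a,b)\neq0$, then $f_{a,b}$ is the characteristic polynomial of an element of the compact set $\mathrm{supp}(\ph)\cap G(\bA)^1$. This gives the assertions about supports. We treat $\Theta_1$ for a fixed $b$, since $\Theta_2$ has the same form. By linearity, assume that $\ph=\ph_\infty\otimes\ph_\fin$. Splitting the integral according to $m=|\det g_\fin|^{-1}$ gives
\[\Theta_1(a,b)=\sum_m\alpha_m(a_\fin)\,\beta_m(a_\infty),\]
where
\begin{align*}
\alpha_m(a)&:=\int_{g\in G(\bA_\fin),\ |\det g|=1/m}\ph_\fin(gC_fg^{-1})\,\Phi_\fin(ge_1)\,dg,\\
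\beta_m(a)&:=\int_{G(F_\infty)}\ph_\infty(gC_fg^{-1})\,\Phi_\infty(ge_1)\,w(|\det g|/m)\,dg.
\end{align*}
Recall that $g=(u,Xu,\dots,X^{n-1}u)$, where $X=gC_fg^{-1}$ and $u=ge_1$. Let $d=[F:\bQ]$.

In $\alpha_m$, the pair $(X,u)$ lies in a fixed compact set. So there is an integer $c\geq1$, independent of $a$ and $m$, such that $cg$ is integral. Then $m':=c^{nd}m$ is the index of $cg\widehat{\cO}_F^n$ in $\widehat{\cO}_F^n$. Hence $m'$ is a positive integer and $m'(cg)^{-1}$ is integral. The matrix $C_f$ is an affine function of $a$ with integer coefficients, and $\ph_\fin$ is invariant under translation by $c_1\M_n(\widehat{\cO}_F)$ for some integer $c_1\geq1$. Therefore $\alpha_m$ is invariant under translation by $c_1m'\widehat{\cO}_F^{n-1}$. Lemma \ref{bound} with $\sigma=2$ gives $\alpha_m\ll m^2$.

In $\beta_m$, the matrix $X$ lies in a fixed compact set. Let $t$ be $1$ plus the Euclidean length of $u\in F_\infty^n$. The entries of $g$ are $O(t)$, and $|\det g|\asymp m\geq c^{-nd}$. It follows that $m\ll t^{nd}$ and that $|\det g|_v\gg t^{-nd}$ at each archimedean place. So the entries of $g^{-1}$ are bounded by a power of $t$, and so is each derivative of $\ph_\infty(gC_fg^{-1})$ with respect to $a$. Since $\Phi_\infty$ decreases faster than any power of $t$, we may differentiate under the integral sign. Lemma \ref{bound}(2) then shows that every derivative of $\beta_m$ is $O(m^{-k})$ for every $k$.

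Thus each $\alpha_m\beta_m$ is a Schwartz--Bruhat function, their supports lie in one compact set, and their sum converges uniformly. On $F^{n-1}$, the Fourier transform of $\alpha_m\beta_m$ is supported in $(c_2m')^{-1}\cO_F^{n-1}$ for a fixed integer $c_2$, and it is $O(m^{-k}(1+|\xi_\infty|)^{-k})$ for every $k$. These values are absolutely summable over $m$ and $\xi$. Applying Poisson summation for each $m$ and adding proves (2).

\

\textbf{Step 3}. We prove (3). Integrating \eqref{Theta} over $a$ replaces $z$ by $Z$ and gives $\widehat\Theta(0,b)$. In $\re(s)>0$, the function $L^S(s)$ has only the simple poles $s=1/j$ for $1\leq j\leq n$. It grows at most polynomially in the strip $\ep\leq\re(s)\leq2$, where $W$ decreases rapidly. By Lemma \ref{cont}, we may move the contour to $\re(s)=\ep$.

Both $W(s)$ and $W(1-s)$ vanish at $1/j$ for $2\leq j\leq n$. The second term has no pole at $s=1$, by \eqref{res} and $\Phi(0)=0$. We obtain
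\[\sum_b\widehat{\Theta}(0,b)=\kappa\sum_{b\in F^\times}\int_{G_b(\bA)}\ph(X)\,d_bX+R(\ph),\]
where
\begin{equation}\label{R}
R(\ph):=\frac{1}{2\pi i}\sum_{b\in F^\times}\int_{\re(s)=\ep}\Big(W(s)\,Z(s,b;\ph,\Phi)-W(1-s)\,Z(s,b;\ph^T,\widehat\Phi)\Big)\,ds.
\end{equation}
The function $E(b):=\int_{G_b(\bA)}\ph\,d_bX$ is smooth and compactly supported on $\bA^1$. Fourier inversion on the compact group $\bA^1/F^\times$ gives
\[\kappa\sum_{b\in F^\times}E(b)=\sum_\chi\int_{\bA^1}E(b)\chi(b)\,d^\times b=\Jone(\ph).\]

It remains to bound $R(\ph)$. The Cartan decomposition gives $h^T=h$. So Lemma \ref{cont} yields, with a constant independent of $h$,
\[|R(\ph)|\ll\sum_{\substack{b\in F^\times:\\ b_S\in\det(\mathrm{supp}\,\ph_S)}}\int_{G_b(\bA^S)}|h(X)|\,\omega_\ep(X)\,d_bX.\]
The summand depends only on the class of $b$ in $(\bA^S)^\times$ modulo $\prod_{v\notin S}\cO_v^\times$. If two values of $b$ in the sum have the same class, their quotient is an $S$-unit lying in a fixed subset of $F_S^\times$ that is compact modulo $\bR_{>0}$. There are finitely many such $S$-units. So each class occurs a bounded number of times, and the sum is $O\big(\int_{G(\bA^S)}|h|\,\omega_\ep\,dg\big)$, as desired.
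\end{proof}

\begin{rmk}
The case $n=2$ of Lemma \ref{final} shows the idea of its proof. Let $U$ be the line through $k_2^{-1}u$, and put $U'=k_1XU$. Then $|\Delta(Y,u)|=\|u\wedge Yu\|$ is the product of $\|u\|$, the factor by which $X$ stretches $U$, and the distance from $u$ to $U'$. The lines $U$ and $U'$ are independent and uniform, so the expectation splits. For larger $n$, the lines become flags, each of which depends on both $k_1$ and $k_2$. The point is that they are still independent.
\end{rmk}

\subsection{Proof of Lemma \ref{final}}\label{prooffinal}
For a subspace $U$ with basis $x_1,\dots,x_j$, put
\[\|X|U\|:=\frac{\|Xx_1\wedge\cdots\wedge Xx_j\|}{\|x_1\wedge\cdots\wedge x_j\|},\qquad\dist(u,U):=\frac{\|u\wedge x_1\wedge\cdots\wedge x_j\|}{\|x_1\wedge\cdots\wedge x_j\|}.\]
A random complete flag in $F_v^n$ is \textbf{uniform} if its law is $K_v$-invariant.

\begin{proof}[Proof of Lemma \ref{final}]
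Fix $u\neq0$. Put $U_0=U_0'=0$, and for $1\leq j\leq n-1$ define successively
\[V_j:=F_vu+U'_{j-1},\qquad U_j:=k_2^{-1}V_j,\qquad U_j':=k_1XU_j=YV_j.\]
Thus $V_j$ is spanned by $u,Yu,\dots,Y^{j-1}u$. We claim that $U_\bullet$ and $U'_\bullet$ are almost surely complete flags, and that they are independent and uniform.

We expose $(k_1,k_2)$ in the following order:
\[k_2^{-1}|_{V_1},\quad k_1|_{XU_1},\quad k_2^{-1}|_{V_2},\quad k_1|_{XU_2},\quad\dots,\quad k_2^{-1}|_{V_{n-1}},\quad k_1|_{XU_{n-1}}.\]
Each subspace in this list is determined by the restrictions that precede it. By induction, the conditional law of $(k_1,k_2)$ at each stage is the invariant measure on the coset consisting of all pairs with the exposed restrictions and equal determinants.

For a proper subspace $U$, let $K(U)$ be the subgroup of $K_v$ that fixes $U$ pointwise. It satisfies $\det K(U)=\det K_v$. It also acts transitively on the subspaces that contain $U$ with codimension $1$, so these carry a unique invariant probability measure $\mu_U$. For a uniform flag, $\mu_U$ is the conditional law of the member after $U$, given $U$ and the earlier members.

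Suppose that the first $2(j-1)$ restrictions are exposed, and that the claim holds for the members of index at most $j-1$. Then $U'_{j-1}$ is a uniform proper subspace. So almost surely $u\notin U'_{j-1}$, and $\dim V_j=j$. Only a proper subspace has been exposed for $k_1$, so the condition on determinants puts no constraint on $k_2$. Hence the conditional law of $k_2^{-1}$ is invariant under left multiplication by $K(U_{j-1})$, and $U_j$ has conditional law $\mu_{U_{j-1}}$. Now expose $k_2^{-1}|_{V_j}$. As $V_j$ is proper, the conditional law of $k_1$ is likewise invariant under $K(U'_{j-1})$, and $U'_j$ has conditional law $\mu_{U'_{j-1}}$. These are the conditional laws of two independent uniform flags, which proves the claim.

For $1\leq j\leq n-1$, we have
\[\|u\wedge Yu\wedge\cdots\wedge Y^ju\|=\dist(u,U'_j)\cdot\|Y|V_j\|\cdot\|u\wedge Yu\wedge\cdots\wedge Y^{j-1}u\|.\]
Since $\|Y|V_j\|=\|X|U_j\|$, it follows that
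\[|\Delta(Y,u)|=\prod_{j=1}^{n-1}\|X|U_j\|\cdot\prod_{j=0}^{n-1}\dist(u,U_j').\]
By the claim and \eqref{omega},
\[\bE\big[D(Y,u)^{s-1}\big]=\omega_s(X)\ \bE\Bigg[\prod_{j=0}^{n-1}\dist(u,U'_j)^{s-1}\Bigg].\]
Integrate against $\Phi_v$. As $\Phi_v$ is $K_v$-invariant, we may replace $U'_j$ by the span of the last $j$ standard vectors. Then $\dist(u,U'_j)=\|(u_1,\dots,u_{n-j})\|$, and we get the stated identity. Tonelli's theorem justifies this for real $s$, and Fubini's theorem for complex $s$.

Finally, let $v$ be finite with $\vol(\cO_v)=1$. Put $q=q_v$ and
\[c_l:=\int_{\cO_v^l}\prod_{j=1}^l\|(u_1,\dots,u_j)\|^{s-1}\,du,\qquad c_0:=1.\]
By homogeneity, the vectors of norm $1$ contribute $(1-q^{-ls})c_l$. Among them, those with $u_l$ a unit contribute $(1-q^{-1})c_{l-1}$. For the others, $(u_1,\dots,u_{l-1})$ has norm $1$, so they contribute $q^{-1}(1-q^{-(l-1)s})c_{l-1}$. Therefore
\[(1-q^{-ls})\,c_l=(1-q^{-1-(l-1)s})\,c_{l-1},\]
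which gives $c_n=(1-q^{-1})L_v(s)$.
\end{proof}

\section{Proof of Theorem \ref{saving}}\label{hecke}

Let $\Gamma=\GL_n(\bZ)$, and let $\cX=G(\bR)^1/\Gamma$ be the space of lattices of covolume $1$. Let $M(N)$ be the set of integer matrices of determinant $\pm N$. We regard functions on $\cX$ as functions on $G(\bR)$ invariant under $\bR_{>0}$, and put $T_NQ(g):=\sum_{\gamma\in M(N)/\Gamma}Q(g\gamma)$.

Clozel, Oh, and Ullmo \cite{COU} proved that there is $\eta_0=\eta_0(n)>0$ such that the Hecke operator of a double coset of degree $d$ has norm $O(d^{1-\eta_0})$ on the space $L_0^2(\cX)$ of functions with mean zero. The set $M(N)$ consists of $O(N^\ep)$ double cosets. So there is $\eta=\eta(n)>0$ such that
\begin{equation}\label{gap}
\|T_N\|_{L_0^2(\cX)}\ll N^{n-1-\eta}.
\end{equation}
Below, $\ep>0$ is arbitrarily small, $A$ depends only on $n$, and both may change from line to line.

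\begin{proof}[Proof of Theorem \ref{saving}]
\textbf{Step 1}. Let $h$ be the finite part of $\ph_N$. The count of Hermite normal forms that gave \eqref{hermite} also gives
\[\int h\,\omega_\ep\,dg=N^{\frac{(n-1)(1+\ep)}{2}}\sum_{d_1\cdots d_n=N}\ \prod_{i=1}^n d_i^{-(i-1)\ep}.\]
The bound for $R(\ph_N)$ now follows from Theorem \ref{main}(3).

\

\textbf{Step 2}. Only the polynomials $f_{a,b}\in\bZ[x]$ with $b=\pm N$ and all roots $O(N^{1/n})$ contribute to $\Jell$ or $\Jred$. Call this set $\cP$. Its members satisfy $a_j\ll N^{j/n}$, so $\#\cP\ll N^{(n-1)/2}$. A monic factor of degree $k$ of a member of $\cP$ has constant term dividing $N$, so there are $O(N^{k(k-1)/(2n)+\ep})$ possible factors. For $1\leq k\leq n-1$ we have
\[k(k-1)+(n-k)(n-k-1)=n(n-1)-2k(n-k)\leq n(n-1)-2(n-1).\]
Hence the number of reducible members of $\cP$ is
\begin{equation}\label{reducible}
O\big(N^{\frac{n-1}{2}-\frac{n-1}{n}+\ep}\big).
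\end{equation}

For $f\in\cP$, put $f_0(x)=N^{-1}f(N^{1/n}x)$, and let $\tau$ be the diagonal matrix with entries $1,N^{-1/n},\dots,N^{-(n-1)/n}$. Then $C_f=N^{1/n}\tau C_{f_0}\tau^{-1}$ and $\tau e_1=e_1$. It follows that $z_\infty(s,f)=N^{(n-1)s/2}z_\infty(s,f_0)$. As $f_0$ has constant term $\pm1$, Lemma \ref{bound} and \eqref{ideals} give
\begin{equation}\label{uniform}
z(\sigma,f;|\ph_N|,|\Psi|)\ll N^{(n-1)\sigma/2}
\end{equation}
for any fixed $\sigma>1$ and any fixed Schwartz--Bruhat function $\Psi=\Psi_\infty\otimes\mathbf{1}_{\widehat\bZ^n}$. The same holds for $\ph_N^T$. Thus $\Theta(a,b)\ll N^{(n-1)/2+\ep}$ on $\cP$, and \eqref{reducible} gives the bound for $\Jred(\ph_N)$.

By \eqref{formula}, it remains to prove that $\Jell(\ph_N)=\Jone(\ph_N)+O(N^{n-1-\delta})$ for some $\delta>0$. In classical terms,
\[\Jell(\ph_N)=\int_{\cX}\ \sum_{\substack{\gamma\in M(N):\\ \det(xI_n-\gamma)\text{ irreducible}}}\ph_\infty(g\gamma g^{-1})\,dg.\]

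\

\textbf{Step 3}. Take $\Psi_\infty\geq1$ on the unit ball in \eqref{uniform}. By Lemma \ref{change}, the left-hand side is an integral over $G(\bR)/\Gamma$ of a sum over the pairs $(\gamma,u)\in M(N)\times\bZ^n$ with $\det(xI_n-\gamma)=f$ and $\Delta(\gamma,u)\neq0$. Integrating over the positive scalars produces a factor at least $\sigma^{-1}\|gu\|^{-n\sigma}$. So for every $r>0$ and $f\in\cP$, with the sum over the same pairs,
\begin{equation}\label{short}
\int_{\cX}\ \sum_{(\gamma,u):\ \|gu\|\leq r}|\ph_\infty(g\gamma g^{-1})|\,dg\ll r^{n\sigma}N^{(n-1)\sigma/2}.
\end{equation}
If $f$ is irreducible, then every $u\neq0$ occurs. Minkowski's theorem then gives $J_f(|\ph_N|)\ll N^{(n-1)/2+\ep}$.

\

\textbf{Step 4}. Let $1\leq H\leq N$. We remove the cusp and the small discriminants. Let $\cX_H\subset\cX$ consist of the lattices with no nonzero vector shorter than $1/H$. Its complement has measure $O(H^{-n})$. By \eqref{short} with $r=1/H$, the complement contributes $O(H^{-n}N^{n-1+\ep})$ to $\Jell(|\ph_N|)$.

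Let $\disc(X)$ be the discriminant of the characteristic polynomial of $X/|\det X|^{1/n}$. Using a smooth cutoff in $H\,\disc(X)$ with values in $[0,1]$, write $\ph_\infty=\ph'+\ph''$. Here $\ph'$ is supported where $|\disc|\geq1/H$ and has $k$-th derivatives $O(H^k)$, while $\ph''$ is supported where $|\disc|\leq2/H$.

As a polynomial in the coefficient of $x$, the discriminant has degree $n$ and leading coefficient $\pm(n-1)^{n-1}$. So when the other coefficients of $f_0$ are fixed, the condition $|\disc|\leq2/H$ confines this coefficient to $n$ intervals of length $O(H^{-1/n})$. Hence only $O(H^{-1/n}N^{(n-1)/2})$ members of $\cP$ meet the support of $\ph''$. By Step 3, the function $\ph''$ contributes $O(H^{-1/n}N^{n-1+\ep})$ to $\Jell(\ph_N)$. Since characteristic polynomials have bounded density, we also have $\int_{G(\bR)^1}|\ph''|\ll H^{-1/n}$.

\

\textbf{Step 5}. By reduction theory, every point of $\cX_H$ has a representative $g$ such that the entries of $g$ and $g^{-1}$ are $O(H^A)$. If $\ph'(g\gamma g^{-1})\neq0$, then $\gamma$ has distinct eigenvalues, so $\Delta(\gamma,\cdot)$ is a nonzero polynomial of degree $n$. It is nonzero at some $u\in\{0,1,\dots,n\}^n$, and then $\|gu\|\ll H^A$. By \eqref{short} and \eqref{reducible}, we may therefore drop the irreducibility condition on $\cX_H$ at a cost of $O(H^AN^{n-1-(n-1)/n+\ep})$.

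For such a $g$, put $Q_g(x):=\sum_{\gamma\in\Gamma}\ph'(x\gamma g^{-1})$. Then
\[\sum_{\gamma\in M(N)}\ph'(g\gamma g^{-1})=(T_NQ_g)(g),\qquad\int_{\cX}Q_g=\int_{G(\bR)^1}\ph'.\]
The sum defining $Q_g$ has $O(H^A)$ nonzero terms. So its derivatives of order at most $n^2$ under left translation are $O(H^A)$. The operator $T_N$ commutes with left translations, and the injectivity radius of $\cX$ at $g$ is $\gg H^{-A}$. Hence \eqref{gap} and the Sobolev inequality give
\[(T_NQ_g)(g)=\frac{\deg(T_N)}{\vol(\cX)}\int_{G(\bR)^1}\ph'+O(H^AN^{n-1-\eta}).\]
Integrating over $\cX_H$ and collecting the errors, we obtain
\[\Jell(\ph_N)-\Jone(\ph_N)\ll N^{n-1+\ep}\big(H^{-1/n}+H^AN^{-\eta}+H^AN^{-(n-1)/n}\big).\]
Taking $H$ to be a sufficiently small power of $N$ finishes the proof.
\end{proof}

\end{document}
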